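\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Multiple dispersion relations for planar graphs]
{Multiple Dispersion Relations for Planar Feynman Graphs with Any Number of Legs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider Feynman integrals of planar graphs with arbitrary numbers of loops
and legs and arbitrary positive internal masses. They are shown to have a
Mandelstam representation, with cuts at the normal thresholds only, in every set
of channels no two of which share an outer face. For $n$ legs this gives
dispersion relations in $[n/2]$ variables at once, and no other set of channels
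has this property for all planar graphs. The legs may be heavy. They and the
remaining invariants need only satisfy an explicit upper bound, which cannot be
raised. In particular, Mandelstam's conjecture for pion--nucleon and
nucleon--nucleon scattering holds for all planar graphs.
\end{abstract}

\maketitle

\section*{Introduction}

The Feynman integral of a graph with massive lines is holomorphic for small
values of the kinematic invariants. Its analytic continuation is ramified along
the Landau variety, whose complexity grows quickly with the graph.
Picard--Lefschetz theory describes the ramification near a general point of this
variety \cite{Ph}, but does not say which points are met on the first sheet.
Dispersion relations are statements of this second kind.

In 1958 Mandelstam \cite{M1} conjectured that the pion--nucleon amplitude is
holomorphic in its two independent invariants except for real cuts, and so is
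given by double Cauchy integrals. He checked this at one loop \cite{M2}, and
found that the analogous statement fails if the external particles are too
heavy. Ladder graphs were treated in \cite{W}. Proofs to all orders were
proposed in \cite{E} and \cite{LPT}, but their authors found a gap \cite{ELPT}.
According to \cite[\S 2.1]{CSZ} it has not been closed, even for the lightest
particle of a theory.

What is known to all orders rests on real Feynman parameters. This includes
dispersion relations in one variable, Nakanishi's integral representation
\cite{N}, and Mizera's crossing theorem for planar graphs \cite{Mi}. These
results do not reach the points at which two large invariants approach their
cuts from opposite sides. For more than four legs, Landshoff and Treiman
\cite{LT} found complex singularities already at one loop, and I know of no
published multiple dispersion relation that holds to all orders.

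Here we determine, for planar graphs with any number of legs, the sets of
channels in which such a relation holds. We regard the dual graph as an
electrical network and deform its conductances by Doob's $h$-transform \cite{D}.
This defines an action of an $n$-dimensional torus on the Schwinger parameters.
Along each orbit the exponent of the integrand is a quadratic form, as it is for
a one-loop graph. The action is a parametric counterpart of the rescalings used
in dual conformal symmetry \cite{DHSS}, \cite{AHPS}, although our integrals need
not have that symmetry. Two estimates for flows in the network then show how far
the contour can be rotated.

The method needs planarity. Mandelstam's conjecture for non-planar graphs is not
settled here.
\medskip

{\bf Conventions.} The metric is mostly minus, so that thresholds are positive.
The invariants are treated as independent complex variables; Gram relations can
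be imposed afterwards. We put $1/\infty=0$ and $\infty\cdot 0=0$. Powers and
arguments take their principal values.

\section{Planar integrals and the question to be answered}

Let $\Gamma$ be a connected graph without bridges, embedded in the interior of a
disc. It has $E\ge1$ edges, with masses $m_e>0$ and exponents $\nu_e>0$. Let
$n\ge2$ legs run without crossings from vertices of $\Gamma$ to the boundary
circle; several legs may start at one vertex. The disc is then divided into $L$
{\it inner} faces and $n$ {\it outer} faces. We number the outer faces so that
leg $j$ lies between faces $j$ and $j+1$ (mod $n$).

The faces are the nodes of the dual graph $\Gamma^*$, and we write $e=uv$ if the
edge $e$ separates the faces $u$ and $v$. Since there are no bridges, $u\ne v$
and at least one of them is inner. The letters $j,k$ will denote outer faces.

Momentum conservation is solved by attaching a vector $x_v$ to each face. The
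edge $uv$ carries the momentum $x_u-x_v$, and leg $j$ carries
$p_j=x_{j+1}-x_j$. A {\it channel} is a pair $\{j,k\}$ of distinct outer faces,
and its invariant is
$$z_{jk}=(x_j-x_k)^2=(p_j+\dots+p_{k-1})^2 .$$
Thus $z_{j,j+1}$ is the squared mass of leg $j$. For $n=4$ the two other
invariants are $s=z_{13}$ and $t=z_{24}$.

For $\al\in\R_{>0}^E$ and functions $f,g$ on the set of faces, put
$$\cE(f,g)=\sum_{e=uv}\al_e(f_u-f_v)(g_u-g_v),\qquad
(\Delta f)_u=\sum_{e=uv}\al_e(f_u-f_v).$$
The first sum is over all edges and the second over the edges bordering $u$. A
function $f$ is {\it harmonic} if $\Delta f=0$ at all inner faces. The block of
$\Delta$ indexed by the inner faces is positive definite, and its determinant
$U$ is the first Symanzik polynomial.

Let $\om^j$ be the harmonic function equal to 1 at $j$ and to 0 at the other
outer faces. By the maximum principle $\om^j\ge0$ and $\sum_j\om^j=1$. For
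$j\ne k$ put
\begin{equation}\label{Lam}
\Lambda_{jk}=-\cE(\om^j,\om^k)=\sum_{e=jv}\al_e\,\om^k_v\ \ge0 .
\end{equation}
For harmonic $f$ we have $\cE(f,f)=\sum_{j<k}\Lambda_{jk}(f_j-f_k)^2$. Hence
Gaussian integration over the inner $x_v$ brings the Feynman integral, up to a
constant factor, to the usual form (see \cite{N})
\begin{equation}\label{I}
I(z)=\int_{\R_{>0}^E}\exp\Big(-\sum_e\al_em_e^2+\sum_{j<k}\Lambda_{jk}z_{jk}\Big)
\,d\varpi,\qquad d\varpi=U^{-D/2}\prod_e\al_e^{\nu_e}\,\frac{d\al_e}{\al_e}.
\end{equation}
We take (\ref{I}) as the definition. For small $z$ it converges when $\re D\le0$
and continues meromorphically in the dimension $D$ (see Lemma 5). All our
statements apply to its value at a regular $D$ and to each Laurent coefficient
at a pole. The letter $I$ stands for any of these.
\medskip

{\bf Definition 1.} The {\it normal threshold} and the {\it quadratic threshold}
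of the channel $\{j,k\}$ are
$$\tau_{jk}=\min_\gamma\Big(\sum_{e\in\gamma}m_e\Big)^2,\qquad
\sigma_{jk}=\min_\gamma\sum_{e\in\gamma}m_e^2 .$$
Here $\gamma$ runs over the paths from $j$ to $k$ in $\Gamma^*$, that is, over
the cuts of $\Gamma$ in this channel. If there is no such path, both thresholds
are infinite and $\Lambda_{jk}=0$.
\medskip

{\bf Definition 2.} Let $\cP$ be a set of channels, and fix all the other
invariants. We say that $I$ has a {\it Mandelstam representation in $\cP$} if
\begin{equation}\label{rep}
I=\Big\langle\rho(\xi),\ \prod_{p\in\cP}\frac1{1-\xi_pz_p}\Big\rangle
\end{equation}
for some distribution $\rho$ supported in $\prod_{p\in\cP}[0,1/\tau_p]$.
\medskip

The right-hand side of (\ref{rep}) is holomorphic in the product of the cut
planes $\C\setminus[\tau_p,\infty)$. The substitution $\xi_p=1/z'_p$ turns it
into the customary integral with kernel $\prod(z'_p-z_p)^{-1}$ and finitely many
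subtractions, which come from the hyperplanes $\xi_p=0$. We ask for which $\cP$
such a representation exists.

A set of channels is called a {\it matching} if no outer face belongs to two of
its members. The members of a matching may overlap in the physical sense, as $s$
and $t$ do.

\section{Results}

{\bf Theorem 1.} {\it The function $I$ extends holomorphically to an open set
$\Omega$, star-shaped about the origin, with the following property. Let $\cP$
be a matching, and let $\theta_1,\dots,\theta_n\in(-\pi/4,\pi/4)$ satisfy
$\theta_j=\theta_k$ for $\{j,k\}\in\cP$. Then $\Omega$ contains every $z$ such
that}
\begin{equation}\label{half}
\begin{array}{ll}
\re\big[e^{i(\theta_j+\theta_k)}(1-z_{jk}/\tau_{jk})\big]>0 &
\mbox{\it for }\{j,k\}\in\cP,\\[3pt]
\re\big[e^{i(\theta_j+\theta_k)}(1-z_{jk}/\sigma_{jk})\big]\ge0 &
\mbox{\it for }\{j,k\}\notin\cP.
\end{array}
\end{equation}

Equal angles $\theta_j$ correspond to the classical rotation of all Schwinger
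parameters by one phase. What is new is that the angles can differ.
\bigskip

{\bf Theorem 2.} {\it Let $\cP$ be a matching, and fix all the other invariants
at real values $z_{jk}\le\sigma_{jk}$. Then $I$ has a Mandelstam representation
in $\cP$.}
\bigskip

{\bf Corollary 1.} {\it Let every edge and leg be a pion or a nucleon, where
$m_\pi\le m_N$, and let an even number of nucleon lines meet at each vertex.
Then the bound $z_{j,j+1}\le\sigma_{j,j+1}$ holds for all legs on the mass
shell. In particular, every planar graph without bridges for $\pi\pi$, $\pi N$
or $NN$ scattering has a Mandelstam representation in its two channels.}
\medskip

Indeed, a cut that isolates a pion leg contains some line, and a cut that
isolates a nucleon leg contains a nucleon line by parity. \quad $\Box$
\medskip

With six legs, for example, we get a triple dispersion relation in the
three-particle invariants $z_{14},z_{25},z_{36}$. A leg can itself be a member
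of $\cP$. Its squared mass may then be anywhere in the cut plane.
\bigskip

{\bf Theorem 3.} {\it Let $D=4$ and $m_e=\nu_e=1$. In each of the following
cases the germ of $I(s,t)$ at the origin has no holomorphic continuation to the
domain $\{\im s>0,\ \im t<0\}$.

a) $\Gamma$ is a triangle whose edges border three given outer faces $a,b,c$;
the variables are $s=z_{ab}$, $t=z_{ac}$; and $z_{bc}$ is fixed in $(0,4)$.

b) $\Gamma$ is the box; the variables are $s=z_{13}$, $t=z_{24}$; and all four
legs have the same squared mass $M^2\in(2,4)$.}
\bigskip

These are the classical anomalous singularities of \cite{KSW}, \cite{M2},
\cite{LT}. We include a proof because they show that both hypotheses of Theorem
2 are sharp. In case b) the quadratic threshold of each leg is 2, so
$\sigma_{jk}$ cannot be replaced by any larger multiple of itself. Case a) with
$z_{bc}=1$, together with Theorem 2, gives the answer to our question.
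\medskip

{\bf Corollary 2.} {\it A set $\cP$ of channels is a matching if and only if $I$
has a Mandelstam representation in $\cP$ for all planar graphs as in \S 1 and
all real values $z_{jk}\le\sigma_{jk}$ of the other invariants.} \quad $\Box$
\medskip

{\bf Remark.} An integral with a polynomial numerator is a combination, with
coefficients polynomial in the external momenta, of integrals (\ref{I}) for the
same graph with shifted $D$ and $\nu_e$, see \cite{T}. So Theorems 1 and 2 also
apply to the scalar coefficients that arise for particles with spin.

\section{The deformation of Schwinger parameters}

\subsection{The torus action}

For $\la\in\R_{>0}^n$ let $h=\sum_j\la_j\om^j$ be the harmonic function with
outer values $\la_j$. It is positive and depends on $\al$. Define
$$(T_\la\al)_e=\al_eh_uh_v\qquad(e=uv).$$

{\bf Lemma 1.} {\it The maps $T_\la$ form an action of the group $\R_{>0}^n$ on
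$\R_{>0}^E$, and}
$$U(T_\la\al)=U(\al)\prod_{v\ {\rm inner}}h_v^2,\qquad
\Lambda_{jk}(T_\la\al)=\la_j\la_k\Lambda_{jk}(\al).$$

{\it Proof.} Mark the objects belonging to $T_\la\al$ with a prime. For any
function $f$,
$$\big(\Delta'(f/h)\big)_u=\sum_{e=uv}\al_e(f_uh_v-f_vh_u)
=h_u(\Delta f)_u-f_u(\Delta h)_u .$$
The last term vanishes for inner $u$. So the inner block of $\Delta'$ is that of
$\Delta$ multiplied on both sides by ${\rm diag}(h_v)$, which gives the formula
for $U$. Also $f/h$ is harmonic for $T_\la\al$ whenever $f$ is harmonic for
$\al$. Hence $\om'^{\,k}=\la_k\om^k/h$, and (\ref{Lam}) gives the formula for
$\Lambda_{jk}$. Finally,
$\sum_k\tilde\la_k\om'^{\,k}=h^{-1}\sum_k\tilde\la_k\la_k\om^k$, so that
$T_{\tilde\la}T_\la=T_{\tilde\la\la}$. The map $T_{(1,\dots,1)}$ is the
identity. \quad $\Box$
\medskip

{\bf Lemma 2.} {\it The action preserves the measure $\prod_ed\al_e/\al_e$.}
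\medskip

{\it Proof.} The action is generated by the vector fields
$$\sum_{e=uv}(\om^j_u+\om^j_v)\,\frac{\partial}{\partial\log\al_e},
\qquad j=1,\dots,n,$$
and we must show that they have zero divergence in the coordinates $\log\al_e$.
Let $G$ be the inverse of the inner block of $\Delta$, extended by zero to the
outer faces. It is symmetric. Differentiating the equations
$(\Delta\om^j)_w=0$ in $\al_e$, where $e=uv$, we obtain
$$\partial\om^j_w/\partial\al_e=-(\om^j_u-\om^j_v)(G_{wu}-G_{wv}).$$
Put $g_w=G_{ww}$. The divergence is then
$$-\sum_{e=uv}\al_e(\om^j_u-\om^j_v)(g_u-g_v)=-\sum_wg_w(\Delta\om^j)_w .$$
This is zero, because $g$ vanishes at the outer faces and $\Delta\om^j$ at the
inner ones. \quad $\Box$
\medskip

Introduce the non-negative numbers
$$\mu_{jk}=\frac12\sum_{e=uv}\al_em_e^2\,(\om^j_u\om^k_v+\om^k_u\om^j_v),
\qquad 1\le j,k\le n,$$
and put
$$Q=\sum_{j,k}\mu_{jk}\la_j\la_k-\sum_{j<k}\Lambda_{jk}z_{jk}\la_j\la_k,\qquad
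W=\prod_{e=uv}h_u^{\nu_e}h_v^{\nu_e}\prod_{v\ {\rm inner}}h_v^{-D},$$
\begin{equation}\label{F}
F(\la,z)=\int_{\R_{>0}^E}W\,e^{-Q}\,d\varpi .
\end{equation}

{\bf Proposition 1.} {\it For $\la\in\R_{>0}^n$, small $z$ and $\re D\le0$ we
have $F(\la,z)=I(z)$.}
\medskip

{\it Proof.} Substitute $T_\la\al$ for $\al$ in (\ref{I}). Apply Lemmas 1 and 2
and the identity $\sum_e\al_eh_uh_vm_e^2=\sum_{j,k}\mu_{jk}\la_j\la_k$.
\quad $\Box$

\subsection{Estimates for the coefficients of $Q$}

Fix a channel $\{j,k\}$. To an edge $e$, directed from $u$ to $v$ in $\Gamma^*$,
assign the number
$$J_e=\al_e(\om^j_u\om^k_v-\om^k_u\om^j_v).$$
It changes sign when the direction is reversed.
\medskip

{\bf Lemma 3.} {\it For every function $g$ on the faces,}
$\sum_{e=uv}J_e\,(g_v-g_u)=\Lambda_{jk}(g_k-g_j)$.
\medskip

{\it Proof.} The total flow of $J$ out of a face $u$ is
$\om^k_u(\Delta\om^j)_u-\om^j_u(\Delta\om^k)_u$. It vanishes at the inner faces
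by harmonicity. It vanishes at the outer faces other than $j$ and $k$, because
$\om^j=\om^k=0$ there. By (\ref{Lam}) it equals $\Lambda_{jk}$ at $j$ and
$-\Lambda_{jk}$ at $k$. Now sum by parts. \quad $\Box$
\medskip

Put $N_{jk}=\mu_{jj}+2\mu_{jk}+\mu_{kk}$, $|\al|=\max_e\al_e$ and
$c_0=\min_em_e^2/(nE)$.
\medskip

{\bf Lemma 4.} {\it For all $\al$ and all channels $\{j,k\}$,}
$$a)\ \ \sigma_{jk}\Lambda_{jk}\le2\mu_{jk},\qquad
b)\ \ \tau_{jk}\Lambda_{jk}\le N_{jk},\qquad
c)\ \ \sum_{l=1}^n\mu_{ll}\ge c_0|\al| .$$

{\it Proof.} In a) and b) we may assume $\Lambda_{jk}>0$. Then $j$ and $k$ lie
in one component of $\Gamma^*$, outside which $J$ vanishes.

a) Let $g$ be the distance from $j$ in this component, the edge $e$ having
length $m_e^2$. Lemma 3 gives
$$\sigma_{jk}\Lambda_{jk}\le\sum_e|J_e|\,m_e^2\le
\sum_{e=uv}\al_em_e^2(\om^j_u\om^k_v+\om^k_u\om^j_v)=2\mu_{jk}.$$

b) With the lengths $m_e$ we get in the same way
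$\sqrt{\tau_{jk}}\,\Lambda_{jk}\le\sum_e|J_e|\,m_e$. Put $f=\om^j+\om^k$. Let
$r=\om^k/f$ where $f>0$, and $r=0$ elsewhere. Then $J_e=\al_ef_uf_v(r_v-r_u)$,
and Lemma 3 with $g=r$ gives
$$\sum_{e=uv}\al_ef_uf_v(r_v-r_u)^2=\Lambda_{jk}.$$
Also $\sum_e\al_ef_uf_vm_e^2=N_{jk}$. By the Cauchy--Schwarz inequality
$\sum_e|J_e|\,m_e\le(N_{jk}\Lambda_{jk})^{1/2}$, and b) follows.

c) Take an edge $e=uv$ with $\al_e=|\al|$, named so that $u$ is inner. The value
$\om^l_u$ is a weighted mean of the neighbouring values, in which $e$ has weight
at least $1/E$. Hence $\om^l_u\ge\om^l_v/E$, and
$$\sum_l\om^l_u\om^l_v\ge\frac1E\sum_l(\om^l_v)^2\ge\frac1{nE}.$$
So this edge alone contributes at least $c_0|\al|$ to $\sum_l\mu_{ll}$.
\quad $\Box$

\subsection{Complex values of $\la$}

Let $S$ be the convex set of all $\la\in(\C\setminus0)^n$ with
$|\arg\la_j|<\pi/4$. Each $h_v$ is a convex combination of the $\la_j$, so $W$
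is holomorphic in $\la\in S$. Put
$$\varepsilon(\la,z)=\inf_\al\frac{\re Q}{|\al|},\qquad
\cD=\{(\la,z):\ \la\in S,\ \varepsilon(\la,z)>0\}.$$
The ratios $\mu_{jk}/|\al|$ and $\Lambda_{jk}/|\al|$ are bounded. Hence
$\varepsilon$ is continuous and $\cD$ is open. Each fibre
$\cD_\la=\{z:(\la,z)\in\cD\}$ is convex, because $Q$ is affine in $z$. It
contains $0$, by Lemma 4c) and the inequalities $\re\la_j\la_k>0$. It follows
that $\cD$ is connected.
\medskip

{\bf Lemma 5.} {\it On $\cD$ the integral (\ref{F}) converges for $\re D\le0$.
It continues meromorphically in $D$, with poles in a set independent of
$(\la,z)$. Its regular values and Laurent coefficients are holomorphic on $\cD$.
When all $|\la_j|=1$, each of them satisfies a bound
$$|F(\la,z)|\le C\,\big(1+|z|+\varepsilon(\la,z)^{-1}\big)^{N}$$
with constants $C,N$ independent of $\la$ and $z$.}
\medskip

{\it Proof.} We use Hepp's sectors \cite{H}. In the sector
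$\al_1\le\dots\le\al_E$ put $\al_l=t_lt_{l+1}\cdots t_E$, so that $t_E=|\al|$
and $t'=(t_1,\dots,t_{E-1})$ runs over the unit cube.

By the matrix-tree theorem \cite{Ch}, $U$ is the sum of $\prod_{e\in B}\al_e$
over the spanning forests $B$ of $\Gamma^*$ with exactly one outer face in each
tree. Moreover, $U\om^j_v$ is the part of this sum in which $v$ lies in the tree
of $j$. These forests are the bases of a matroid, so the greedy basis minimizes
all the numbers $|B\cap\{1,\dots,l\}|$ at once. Its monomial in the $t_l$
therefore divides all the others. Thus $U$ is this monomial times a polynomial
$U_0(t')\ge1$, and each $\om^j_v$ is a smooth function of $t'$ on the closed
cube.

Consequently $W$ and $q=Q/t_E$ are smooth functions of $t'$, holomorphic in
$(\la,z)$, and $\re q\ge\varepsilon$. Integrating over $t_E$, we find that the
sector contributes
$$\Gamma(\kappa)\int_{[0,1]^{E-1}}U_0^{-D/2}\,W\,q^{-\kappa}
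\prod_{l<E}t_l^{a_l-1}dt_l .$$
Here $\kappa=\sum_e\nu_e-LD/2$ and $a_l=\nu_1+\dots+\nu_l-b_lD/2$, with integers
$b_l\ge0$. This converges for $\re D\le0$. Repeated integration by parts in the
$t_l$ continues it in $D$. The result is bounded in terms of finitely many
$t'$-derivatives of $U_0^{-D/2}Wq^{-\kappa}$. If all $|\la_j|=1$, then
$\re h_v\ge2^{-1/2}$ and the derivatives of $q$ are $O(1+|z|)$. This gives the
stated bound, locally uniformly in $D$ away from the poles. Cauchy's formula in
$D$ transfers it to the Laurent coefficients. \quad $\Box$
\medskip

{\bf Proposition 2.} {\it The functions $F(\la,\cdot)$, $\la\in S$, are the
restrictions of one holomorphic function on the star-shaped open set
$\Omega=\bigcup_{\la\in S}\cD_\la$. This function extends $I$.}
\medskip

{\it Proof.} By Proposition 1 and continuation in $D$, the derivatives
$\partial F/\partial\la_j$ vanish for real $\la$ near $(1,\dots,1)$ and small
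$z$. Hence they vanish on all of the connected set $\cD$. Let $\la,\la'\in S$.
The segment $[\la,\la']$ is compact, so its product with some neighbourhood of
$z=0$ lies in $\cD$. Thus $F(\la,\cdot)=F(\la',\cdot)$ near $0$, and therefore
on the whole convex set $\cD_\la\cap\cD_{\la'}$. \quad $\Box$

\section{Proofs of the theorems}

{\it Proof of Theorem 1.} Take $\la_j=e^{i\theta_j}$, and for
$p=\{j,k\}\in\cP$ write $\theta_p=\theta_j=\theta_k$. The pairs of $\cP$ are
disjoint, so the terms of $Q$ can be grouped as follows:
\begin{equation}\label{split}
\begin{split}
Q={}&\sum_{p\in\cP}e^{2i\theta_p}(N_p-\Lambda_pz_p)
+\sum_{j\ {\rm unmatched}}e^{2i\theta_j}\mu_{jj}\\
&+\sum_{\{j,k\}\notin\cP}e^{i(\theta_j+\theta_k)}(2\mu_{jk}-\Lambda_{jk}z_{jk}).
\end{split}
\end{equation}
By Lemma 4a), the number
$$2\mu_{jk}-\Lambda_{jk}z_{jk}=(2\mu_{jk}-\sigma_{jk}\Lambda_{jk})
+\sigma_{jk}\Lambda_{jk}(1-z_{jk}/\sigma_{jk})$$
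is a non-negative combination of $1$ and $1-z_{jk}/\sigma_{jk}$. By (\ref{half})
and the inequality $|\theta_j+\theta_k|<\pi/2$, the last sum in (\ref{split})
has non-negative real part.

In the same way, Lemma 4b) shows that $N_p-\Lambda_pz_p$ is $N_p$ times a convex
combination of $1$ and $\zeta_p=1-z_p/\tau_p$. Let $\eta$ be the least of the
numbers $\cos2\theta_j$ for $1\le j\le n$ and $\re(e^{2i\theta_p}\zeta_p)$ for
$p\in\cP$. It is positive by (\ref{half}). Since $N_{jk}\ge\mu_{jj}+\mu_{kk}$,
Lemma 4c) gives
\begin{equation}\label{low}
\re Q\ \ge\ \eta\sum_j\mu_{jj}\ \ge\ c_0\,\eta\,|\al| .
\end{equation}
Hence $z\in\cD_\la\subset\Omega$, and Proposition 2 applies. \quad $\Box$
\bigskip

{\it Proof of Theorem 2.} The function $I$ does not depend on a channel with
infinite threshold, so we may assume that all $\tau_p$ are finite. Let
$z_p\notin[\tau_p,\infty)$ for all $p\in\cP$, so that $\zeta_p\ne0$ and
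$|\arg\zeta_p|<\pi$. Choose
$$\theta_p=-\tfrac14\arg\zeta_p\quad(p\in\cP),\qquad
\theta_j=0\quad(j\mbox{ unmatched}).$$
Then $\re(e^{2i\theta_p}\zeta_p)=|\zeta_p|\cos(\frac12\arg\zeta_p)>0$. For the
other channels $1-z_{jk}/\sigma_{jk}$ is real and non-negative. So (\ref{half})
holds, and $I$ is holomorphic in the product of the cut planes.

We next bound its growth. Put $w_p=1/z_p$ and $K_p=[0,1/\tau_p]$. Suppose that
each $w_p$ stays in a fixed bounded set, at distance at least $\delta\le1$ from
$K_p$. Then $|z_p|\le1/\delta$. Also $\zeta_p=(w_p-1/\tau_p)/w_p$, so
$|\arg\zeta_p|$ is the angle under which $K_p$ is seen from $w_p$. Hence
$|\zeta_p|\ge c\delta$ and $\pi-|\arg\zeta_p|\ge c\delta$ for some constant
$c>0$, and $\eta\ge c'\delta^2$. By (\ref{low}) and Lemma 5,
\begin{equation}\label{growth}
|I|\le C'\delta^{-2N}.
\end{equation}

Define a linear functional on polynomials by
$$\langle\rho,g\rangle=\oint g(w)\,I\prod_{p\in\cP}\frac{dw_p}{2\pi i\,w_p},$$
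where each $w_p$ runs once around $K_p$. Taking large circles, we see that
$\langle\rho,\xi^a\rangle$ is the coefficient of $z^a$ in the Taylor series of
$I$ in the variables $z_p$.

Let $g$ be a product of Chebyshev polynomials of the segments $K_p$, each of
degree at most $d$, where $d\ge1$. Integrate over the ellipses with foci at the
ends of $K_p$ whose semi-axes add up to $1+1/d$ times half the length of $K_p$.
On them $g$ is bounded independently of $d$, and their distance from $K_p$ is at
least a constant times $d^{-2}$. By (\ref{growth}),
$\langle\rho,g\rangle=O(d^{4N})$. The Chebyshev coefficients of a smooth
function on $K=\prod K_p$ decrease faster than any power of the degree, with
constants controlled by its $C^r$-norms. Therefore $\rho$ extends to a
distribution supported in $K$.

Both sides of (\ref{rep}) are now holomorphic in the product of the cut planes,
and they have the same Taylor series at the origin. \quad $\Box$
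\bigskip

{\it Proof of Theorem 3.} Put $d=2$ in case a) and $d=3$ in case b). Index the
$d+1$ edges by the outer faces that they border. Up to a constant factor,
$$I=\int_{y_j\ge0,\ \sum y_j=1}\frac{dy}{q^{\,d-1}},\qquad
q=1-\sum_{j<k}z_{jk}y_jy_k .$$
If $z_{jk}=|e_j-e_k|^2$ for unit vectors $e_j$ of the Euclidean space $\R^d$,
then $q=|\sum y_je_j|^2$. In case a) choose $e_b,e_c$ with
$|e_b-e_c|^2=z_{bc}$, and let $e_a=-(e_b+e_c)/|e_b+e_c|$. In case b) take
$$e_{1,3}=(\pm\sqrt{1-\beta^2},\,0,\,\beta),\qquad
e_{2,4}=(0,\,\pm\sqrt{1-\beta^2},\,-\beta),\qquad M^2=2+2\beta^2 .$$
In both cases the $e_j$ are the vertices of a simplex with the origin in its
interior.

Let $z^*=(s^*,t^*)$ be the resulting values of the two variables; they are
positive. At $z^*$ the function $q$ has a single zero $y^*$, which is an
interior non-degenerate minimum. It follows that $\re q>0$, and so $I$ is
holomorphic, on the convex set $R=\{\re s<s^*,\ \re t<t^*\}$. This set contains
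the origin.

By the Morse lemma with parameters, $q=\ell(s,t)+w_1^2+\dots+w_d^2$ in suitable
analytic coordinates near $y^*$. Here $\ell(z^*)=0$. Both partial derivatives of
$\ell$ at $z^*$ have the form $-y_j^*y_k^*$, so they are negative. Take real
$(s,t)\in R$ near $z^*$ and average over the spheres $|w|=r$. Up to a function
holomorphic near $z^*$, we obtain
$$I=\int_0^{r_0}\frac{\gamma(r^2,s,t)\,r^{d-1}\,dr}{(\ell+r^2)^{d-1}},$$
where $\gamma$ is holomorphic and $\gamma(0,z^*)\ne0$.

For $d=2$ substitute $r^2$ as the variable. For $d=3$ extend the even integrand
to $[-r_0,r_0]$ and take the residue at $r=i\sqrt\ell$. This gives
$I=A\log\ell+B$ and $I=A\,\ell^{-1/2}+B$ respectively, with $A,B$ holomorphic in
a ball $V$ about $z^*$ and $A$ nowhere zero. Hence one of the identities
\begin{equation}\label{id}
\exp\big((I-B)/A\big)=\ell,\qquad (I-B)^2\,\ell=A^2
\end{equation}
holds on $V\cap R$.

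Suppose that $I$ continued holomorphically to $H=\{\im s>0,\ \im t<0\}$. The
continuation would agree with $I$ on the convex set $H\cap R$. So (\ref{id})
would hold on the convex set $V\cap H$, and $\ell$ would have no zeros there.
But the tangent line of the smooth curve $\ell=0$ at $z^*$ is spanned by a real
vector whose components have opposite signs. This curve therefore meets
$V\cap H$, a contradiction. \quad $\Box$

\end{document}
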